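# Every polyhedral surface folds with polynomially many triangles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed orientable polyhedral surface of genus $g$ with $n$ cone points has a piecewise linear isometric embedding in $\mathbb R^3$ with $(g+n+3)^{O(1)}$ faces. The bound does not depend on the metric, and a single triangulation of polynomial size serves for all such surfaces. No linear bound is possible: almost every surface tiled by $m$ unit squares needs at least $c\,m\sqrt{\log m}$ faces.

## 1. Introduction

A *polyhedral surface* is a closed, connected, oriented surface $S$ whose metric is Euclidean apart from finitely many cone points. An *origami embedding* is an injective map $S\to\mathbb R^3$ that is an isometry on each face of some triangulation of $S$ by Euclidean triangles.

**Previous results.** Burago and Zalgaller [BZ] proved that every polyhedral surface has an origami embedding. The number of faces in their construction depends on the metric. In July 2026, Demaine and O'Rourke [DO] wrote of this theorem: "We know of no upper bound on the number of triangles." Bern and Hayes [BH] gave another construction, which yields flat foldings and nearly isometric embeddings.

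Apart from the convex case, covered by Alexandrov's theorem, uniform bounds were known for flat tori.

- Lazarus and Tallerie [LT] found one triangulation, with 2434 faces, that realizes all flat tori.
- Schwartz [S] showed that the least number of vertices of an origami torus is eight.
- Doyle and Schwartz [DS] realized almost every flat torus with eight vertices, and Lander [L] added the square and hexagonal tori.
- Doyle, Lander, Schwartz and Trettel [DLST] proved that one eight-vertex triangulation realizes every flat torus.

In higher genus, Zou [Z] and Rajwani [R] constructed particular hyperbolic surfaces in $\mathbb H^3$. I know of no earlier bound in terms of $g$ and $n$ alone, even an ineffective one.

**New results.**

**Theorem 1.** *There is an absolute constant $C$ such that every polyhedral surface of genus $g$ with $n$ cone points has an origami embedding with at most $(g+n+3)^C$ faces.*

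In particular, an orientable closed surface glued from $m$ triangles of arbitrary shapes can be folded with $m^{O(1)}$ triangles.

**Theorem 2.** *For all $g,n$ there is a simplicial triangulation $U_{g,n}$ with $(g+n+3)^{O(1)}$ faces such that every polyhedral surface of genus $g$ with at most $n$ cone points has an origami embedding whose triangulation is isomorphic to $U_{g,n}$.*

For example, one triangulation of size $g^{O(1)}$ realizes all translation surfaces of genus $g\ge2$. As in [LT], adjacent faces may be coplanar.

For permutations $a,b$ of $\{1,\dots,m\}$, form $S(a,b)$ from $m$ unit squares. Glue the right side of square $i$ to the left side of square $a(i)$, and its top to the bottom of square $b(i)$.

**Theorem 3.** *There is $c>0$ such that, for independent uniformly random $a,b$, with probability tending to $1$, the surface $S(a,b)$ is connected and each of its origami embeddings has at least $c\,m\sqrt{\log m}$ faces.*

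Thus the optimal bound in Theorem 1 is superlinear and at most polynomial. I have not computed $C$, and the proof gives a large value.

**Method.** We remove the long thin parts of $S$, which prevent a compactness argument. The rest is embedded smoothly at a very small scale, leaving a straight corridor of exactly the right length for each thin part (§§2–3). The thin parts are folded over antiprisms, at a cost independent of their lengths (§4). The rest is crumpled along a Voronoi diagram until it is exactly isometric (§§5–6).

The zigzag ridges of §5 develop the basic fold of [BZ]. Our version needs no conformality, so the Nash–Kuiper theorem is not used. As in [DS, L, DLST], we work near a collapsed configuration.

**Conventions for §§2–6.** Put $N=g+n+3$. The letter $P$ denotes $N^{C}$, with an absolute exponent that may change at each occurrence. When we choose a quantity to be $1/P$, its exponent is large in terms of the earlier ones. We write $a\approx b$ for $a/P\le b\le Pa$.

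A smooth map is *tame at scale $s$* if, with lengths measured in units of $s$, its derivatives of each order $j\ge1$ are bounded by $N^{C_j}$. For an immersion or diffeomorphism we also require the least singular value of the differential to be at least $1/P$. Derivative bounds of this kind survive composition, inversion, cutoffs of width $1/P$, sums of $P$ terms, and integration along tame curves of length at most $P$. We apply only boundedly many such operations in succession.

There are two small parameters, $\eta$ and $\delta=1/k$. The quantities $P$ never depend on them. The letter $Q$ denotes $(N/\eta)^C$, again with a varying absolute exponent. The proof imposes finitely many conditions of the forms $\eta\le1/P$ and $\delta\le 1/Q$. They can all be met by taking first $1/\eta$, and then $k$, to be fixed powers of $N$.

## 2. Core, necks and caps

**Proposition 4.** *Disjoint smooth closed curves cut $S$ into $O(N)$ caps, $O(N)$ necks, and a possibly disconnected core $\Sigma_0$ bounded by all these curves. There is a smooth function $\sigma>0$ near $\Sigma_0$ such that the following hold.*

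*(a) For $x\in\Sigma_0$, the disc of radius $\sigma(x)/P$ about $x$ is an embedded Euclidean disc. In it, at scale $\sigma(x)$, the function $\log\sigma$ is tame and $\partial\Sigma_0$ is empty or one tame arc. Along each boundary curve, $\sigma\approx$ the length of the curve. Also $\int_{\Sigma_0}\sigma^{-2}\,dA\le P$.*

*(b) A cap is a round cone, of some radius $L$ and circumference at most $PL$.*

*(c) A neck is $[0,T]\times\mathbb R/\mathbb Z$ with metric $dt^2+(\lambda+t\kappa(y))^2dy^2$. Either $\kappa$ is a constant in $[0,\pi]$, or $\kappa$ is tame, $1\le\kappa\le P$ and $\max\kappa\le2\min\kappa$. The longer boundary curve has length $\lambda'\le PT$.*

*Proof.* Remove the cone points and three further points. The remaining Riemann surface has a complete hyperbolic metric of area $A=O(N)$. Write the flat metric as $\sigma^2$ times the hyperbolic one, and put $u=\log\sigma$. Then $\Delta u=-1$ for the hyperbolic Laplacian, and $u\to-\infty$ at the punctures. For $a<b$, testing against the compactly supported function $\min((u-a)_+,b-a)$ gives
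$$\int_{\{a<u<b\}}|\nabla u|^2\le(b-a)A. \tag{1}$$

We use the collar theorem [Bu, Ch. 4]. The cusps and the $O(N)$ simple closed geodesics shorter than $1/2$ have disjoint cylindrical neighbourhoods. Each has a coordinate $w=w_1+iw_2$, with $w_2\in\mathbb R/2\pi\mathbb Z$, in which the hyperbolic metric is $e^{v(w_1)}|dw|$. Here $e^{-v}$ is $|w_1|$ or $\cos(cw_1)/c$.

Take the parts where the circles $w_1=\text{const}$ have length at most $1$. Outside them the injectivity radius is bounded below. They remain embedded when prolonged until the circles have length $2$. Since $|(e^{-v})'|\le1$, this prolongation has $w_1$-length at least $\pi$. For the same reason $e^{-v}\le2\pi+d$ at *depth* $d$, meaning $w_1$-distance from the ends.

**A derivative bound.** Every point is therefore the centre of a conformal unit disc on which the hyperbolic metric is $e^v|dw|$, with $v$ having bounded derivatives. The flat metric is $e^U|dw|$, where $U=u+v$ is harmonic.

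Let $a$ be a median of $u$ on the disc. Apply the $L^4$ Sobolev–Poincaré inequality to $u-a$ truncated at $\pm b$. By (1) and conformal invariance of the energy,
$$b^4\,\bigl|\{|u-a|\ge b\}\bigr|\le Cb^2A^2 .$$
Hence $\|u-a\|_{L^1}=O(N)$. By interior estimates for harmonic functions, the derivatives of $U$ of each positive order are $O(N)$ on the half disc.

This proves the interior assertions of (a) outside the cylinders and at depth $O(\log N)$ within them. The integral in (a) is at most $A$.

**The cylinders.** On a cylinder, $\Theta=U_{w_1}-iU_{w_2}$ is holomorphic and $O(N)$. Its Fourier expansion gives $\Theta=\alpha+O(Ne^{-d})$ with $\alpha$ real. Choose the direction of $w$ so that $\alpha\ge0$. At depth at least $d_0=C\log N$, the flat metric is a constant multiple of
$$|e^{\alpha w}(1+q(w))\,dw|,\qquad q=\sum_{j\ne0}c_je^{jw},\qquad \sum|c_je^{jw}|\le Pe^{-d}.$$
In a cusp, $2\pi\alpha$ is the cone angle and only $j>0$ occur.

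Suppose the cylinder is a cusp or $\alpha\le1/2$. Then $|\alpha+j|\ge1/2$ for all $j$ that occur. Set
$$q_1=\sum\frac{c_je^{jw}}{\alpha+j},\qquad \tilde w=w+\frac{\log(1+\alpha q_1)}{\alpha},$$
with $\tilde w=w+q_1$ if $\alpha=0$. Then $e^{\alpha\tilde w}d\tilde w=e^{\alpha w}(1+q)\,dw$. For large $C$, the map $\tilde w$ is $C^1$-close to $w$, so it is a coordinate. We use it in place of $w$, and the metric becomes exactly rotationally symmetric.

In the remaining case $\alpha>1/2$. For large $C$ we then have $|\Theta-\alpha|\le\alpha/100$ and $|U-\alpha w_1-\text{const}|\le1/100$.

Leave cylinders shorter than $2d_0+10$ in the core. In each other cylinder, take a subcylinder $x_0\le w_1\le x_1$, of length at least $2$, whose ends have depth about $d_0+2$. For a cusp, $x_0=-\infty$ and this is a cap. For $\alpha\le1/2$ it is a neck with $\kappa=2\pi\alpha$.

In the remaining case, follow the flat geodesics normal to $\{w_1=x_0\}$. Their angle $\psi$ with the $w_1$-direction satisfies
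$$\psi'=U_{w_2}\cos\psi-U_{w_1}\sin\psi,$$
so $|\psi|\le1/50$. The initial curve has curvature $e^{-U}U_{w_1}$, which is positive and constant up to a factor $2$. Its parallel curves are thus immersed graphs over the $w_2$-circle, and they move monotonically.

Stop at the first time $T$ at which a parallel curve touches $\{w_1=x_1\}$. The curves sweep out an embedded neck of the form (c), where $y$ is normalized arclength on the initial curve. Length along each normal geodesic agrees within 3% with a fixed multiple of $\int e^{\alpha w_1}dw_1$. So the last curve lies within $O(1/\alpha)$ of $\{w_1=x_1\}$.

In all cases the outer curve has length $\approx e^{U(x_1)}\approx\sigma$, and the width is at least $c\,e^{U(x_1)}/(1+\alpha)$. Since $\alpha=O(N)$, the length inequalities follow. The boundary curves are tame by the formulas for the metric. ∎

In each neck, call $\{|t-T/2|\le\min(T/4,\lambda')\}$ the *middle annulus*, and put $\sigma=\lambda'$ there. The rest of the neck consists of two *bands* of equal width $L\ge\lambda'/P$.

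Let $\Sigma$ be the union of the core and the middle annuli. Property (a) holds for $\Sigma$, and
$$\sigma\le PL\quad\text{on the boundary of every band or cap of width }L. \tag{2}$$
There is no upper bound on $L/\sigma$, nor on the ratio of the scales at the two ends of a band. On a cap we use the angular coordinate $y\in\mathbb R/\mathbb Z$.

## 3. A small smooth model

**Proposition 5.** *For $\eta\le1/P$ there is a smooth embedding $F:\Sigma\to\mathbb R^3$ with unit normal $\nu$, and for each band or cap $B$ a solid right circular frustum $K_B$ (a cone if $B$ is a cap), as follows. The slant height of $K_B$ is the width of $B$, and:*

*(i) $F/\eta$ is a tame immersion at scale $\sigma$.*

*(ii) If $|F(x)-F(x')|\le\eta\sigma(x)/P$, then $d(x,x')\le P|F(x)-F(x')|/\eta$.*

*(iii) $F$ maps the boundary curves of $B$ to the rims of $K_B$. In a collar of width $\sigma/P$ about such a curve, consider the point with coordinate $y$ at signed distance $t$ into $B$. It goes to the point of the extended lateral surface on the meridian $2\pi y$, at signed distance $\eta t$ from the rim. There $\nu$ points outward.*

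*(iv) Let $K_B^+$ be the convex hull of $K_B$ and the $\eta\sigma/P$-neighbourhoods of its rims. These sets are pairwise disjoint. If the ball of radius $\eta\sigma(x)/P$ about $F(x)$ meets $K_B^+$, then $x$ lies in one of the collars of $\partial B$ from (iii).*

The formula in (iii) also extends $F$ slightly into $B$.

*Proof.* **Step 1: a Morse function.** Measure lengths locally in units of $\sigma$. Take a tame $f_0$ on $\Sigma_0$ with $|f_0-\log\sigma|=O(\log N)$ which, near each boundary curve, is a constant plus the rescaled distance to that curve.

Cover the complement of a thinner boundary collar by at most $P$ discs $D_i$, with Euclidean coordinates $z_i$ and cutoffs $\chi_i$ equal to $1$ on $D_i$. Put
$$f=f_0+\sum\chi_i\,a_i\cdot z_i,$$
where the $a_i$ are independent and uniform in a disc of radius $1/P$.

We use the quantitative Sard argument (cf. [Y]). On $D_i$ we have $\nabla f=G+a_i$, with $G$ tame and independent of $a_i$. Cover $D_i$ by $O(\beta^{-2})$ squares of side $\beta$. If $DG$ has a singular value at most $\beta$ somewhere in a square, then the $\beta^2$-neighbourhood of the $G$-image of that square lies in a $P\beta\times P\beta^2$ rectangle. These rectangles have total area at most $P\beta$. So for $\beta=1/P$, some choice of the $a_i$ has the following property: at every point, either $|\nabla f|\ge\beta^2$, or both singular values of the Hessian exceed $\beta$.

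By the inverse function theorem, the critical points are $1/P$ apart, so there are at most $P$ of them. Moreover, outside discs of any prescribed inverse polynomial radius about them, $|\nabla f|$ has an inverse polynomial lower bound.

Using cutoffs, replace $f$ by its quadratic Taylor polynomial near each critical point. Then add small constants near the critical points and the boundary curves, so that all critical and boundary values are $1/P$ apart. We still have $\sigma\approx e^f$. Every level set has length at most $P$, since it meets each of $P$ small discs in boundedly many short arcs.

**Step 2: nodes and links.** Take $\varepsilon=1/P$. For a critical point of value $c$, the component of $\{|f-c|\le\varepsilon\}$ containing it is a disc or, by orientability, a pair of pants. Call it a *node*.

The rest of $\Sigma_0$ consists of annuli foliated by level circles. In each, choose one or more interior subannuli as further nodes, and call the remaining subannuli *links*. Do this so that $f$ varies by between $1/P$ and $1$ on each piece. There are at most $P$ pieces, and $\sigma$ is constant up to a factor $P$ on each.

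An annular piece has tame coordinates given by $f$ and by normalized arclength along level circles, measured from one gradient line. A disc has its Morse chart.

For a pair of pants, write $f-c=\varepsilon XY$ near the saddle. The node is the fixed cross $\{|XY|\le1,\ |X|,|Y|\le2\}$ together with two strips foliated by level arcs. Parametrize these arcs by integrating a positive tame density that equals $|dX|$ or $|dY|$ near the ends and has total mass $10$.

Thus each node, slightly enlarged, is tamely diffeomorphic to one of finitely many fixed models, with level curves going to level curves.

**Step 3: the layout.** We describe the image of $F/\eta$. Order the nodes so that their scales satisfy $s_1\le s_2\le\cdots$. Each boundary circle of a node starts a *connection*, which is one of the following:

- a link leading to another node;
- a link, a neck and a link, leading to another node;
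- a link and a cap.

Number the connections $e=1,\dots,M$, where $M\le P$. Put $\rho=c/M$, with $c$ a small absolute constant. In cylindrical coordinates $(r,\vartheta,z)$, call the half-plane $\vartheta=e/M$ *page $e$*.

Fix an embedding of each model in the unit ball, as a sphere with holes. Let it end in round cylinders of radius $1/100$ about rays $\vartheta=0$, $z\in\{0,\pm\frac12\}$, with the level circles there going to cross-sections. Place node $j$ as such a copy, scaled by $s_j$ and centred on the axis at height $100(s_1+\dots+s_j)$.

Continue each end of node $j$ as a round tube, tapering to radius $\rho s_j$ before $r=2s_j$. Its centre line stays in its horizontal plane. It runs out to $r=3s_j$, follows that circle to the page of its connection, and then runs radially outward. Round the corners at scale $s_j/10M$. Complete each connection within its page as follows, where $i<j$.

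- *A link between nodes $i$ and $j$.* Here $s_i\approx s_j$. Run both tubes out to $r=10s_j$. Join them by a tube parallel to the axis, interpolating the radii and rounding the corners.
- *A neck between nodes $i$ and $j$.* Stop the tubes at $r=5s_i$ and $r=5s_j$. Continue each by a coaxial frustum of slant height $L/\eta$ whose far rim has radius $\rho s_j$. Join the far rims by a U-shaped tube with crossbar at $r=L/\eta+10s_j$. This tube is for the middle annulus. It is tame at scale $s_j\approx\lambda'$, because both far rims are within $O(s_j)$ of the level $r=L/\eta$.
- *A cap at node $j$.* Stop at $r=5s_j$ and attach a cone of slant height $L/\eta$.

By (2), $L/\eta\ge100s_j$. So the frusta and cones have slope at most $\rho/99$. Adjust the tube radii near each rim so that the tube continues the lateral surface.

We check separation. The part belonging to node $j$, up to $r=4s_j$, lies in a ball of radius $5s_j$. The balls of nodes $i$ and $j$ are at least $90\max(s_i,s_j)$ apart. Tubes from the same node follow horizontal planes at least $s_j/2$ apart.

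Every remaining point of connection $e$, including the frusta, lies within $\rho r$ of page $e$, and at such a point of a tube $r$ is at least the local scale divided by $P$. This separates different connections. A radial leg avoids the other balls because of its height $z$. A crossbar ending at node $j$ passes outside the balls of index at most $j$ and below the others. The two legs of a connection are at least $90s_j$ apart. Hence nonadjacent parts are separated by at least $1/P$ times the larger of their scales.

**Step 4: the parametrization.** It remains to map each link and middle annulus onto its tube. Near both ends the map is prescribed, by a node or by (iii). Choose all these prescriptions to preserve orientation for the outward normal. In annulus and tube coordinates they then have the form
$$(t,y)\mapsto(a(t),b(t,y)),\qquad a'\ge1/P,\quad \partial_yb\ge1/P .$$
Join the two functions $a$ by a tame increasing function. Extend each $b$ by smoothly freezing $t$, and take a convex combination of their lifts, with weights depending on $t$. The result is a tame diffeomorphism.

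Multiply everything by $\eta$. Properties (i) and (iii) hold by construction, and (ii) and (iv) follow from the separation in Step 3. ∎

## 4. Folding the bands and caps

Put $\ell=\delta\sigma$. We now start to define the origami embedding $\iota$.

Consider a band of width $L$. On its inner curve (the one with smaller $t$) let $A_i$ be the point $y=i/k$. Let $B_i$ be the apex of the isosceles triangle with base $A_iA_{i+1}$ and legs of length $L$, pointing into the band.

The point $B_i$ is within $P\delta\ell$ of the point $y=(i+\frac12)/k$ of the outer curve. Indeed, the midpoint of the base is within $P\delta^2\sigma$ of the inner curve, and by (2) the altitude has length $L-O(P\delta^2\sigma)$. If $\kappa$ is constant, the altitude lies on the normal geodesic by symmetry. Otherwise its direction differs from the normal by at most $P\delta^2$, and $L\le P\sigma$ on the outer curve because $\kappa\ge1$.

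The coordinate $y$ is monotone along each leg, so the legs form a simple zigzag. The $2k$ triangles $A_iA_{i+1}B_i$ and $B_{i-1}B_iA_i$ therefore tile a polygonal band. All are isosceles with legs $L$. In a cap we likewise use the $k$ isosceles triangles with apex at the centre and bases $A_iA_{i+1}$.

Let $\Sigma_\delta$ be the closure of the complement of all these triangles. Its boundary edges have lengths $\approx\ell$.

Send $A_i$ to $F(A_i)$. Send the $B_i$ to the points of the other rim on the meridians $2\pi(i+\frac12)/k$, and translate that regular polygon along the axis until all legs have length exactly $L$. If $r_1,r_2$ are the rim radii, the squared legs before translation are $L^2+2r_1r_2(1-\cos(\pi/k))$. So the translation is at most $P\delta\ell$. For a cap, send the centre to the apex of $K_B$.

We obtain the vertices of a convex antiprism or pyramid, with
$$\iota(p)=F(p)+O(P\delta\ell)\quad\text{at each vertex $p$ of }\partial\Sigma_\delta. \tag{3}$$

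The legs now have the right length, but the bases are too short. Consider a lateral face with apex $b$, base midpoint $c$ and half-base $E'$. Its intrinsic half-base $E$ satisfies $E'\le P\eta E<E$. Put $h=\sqrt{E^2-E'^2}$. Since $|b-c|^2=h^2+(L^2-E^2)$, there is a point $m$ on the outer side of the face, in its plane of symmetry, with
$$|m-c|=h,\qquad |m-b|=\sqrt{L^2-E^2},\qquad \angle cmb=\pi/2 .$$
Crease the intrinsic triangle along its altitude and send its base midpoint to $m$. This maps it isometrically onto a *tent* of two triangles.

Because of the right angle, $m$ projects to an interior point of the altitude of the face. Thus nearest-point projection to the convex polytope maps each tent injectively into its own face, meeting the boundary of that face only in the legs. So $\iota$ embeds each polygonal band or cap. Its image lies in $K_B^+$, so different images are disjoint.

By (2), $h/L\le P\delta$. This gives two further facts:

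- $m-c=h(\nu+O(P\delta))$;
- a segment in a tent triangle that joins the two ends of the band or cap has direction within $P\delta$ of the nearby meridian.

## 5. Folding the rest

All constructions in this section take place at distances at most $Q\ell$, which is much smaller than $\sigma/P$. We may therefore work in Euclidean charts, on which $\ell$ varies by a factor of at most $2$.

### 5.1 A Voronoi diagram

Given a finite set of *sites*, let $\Gamma$ be the part of its Voronoi graph in $\Sigma_\delta$. If an edge contains the midpoint of the two sites it separates, make that midpoint a vertex of $\Gamma$.

**Lemma 6.** *There is a set of at most $Pk^2$ sites, including the vertices of $\partial\Sigma_\delta$, such that:*

*(a) sites are at least $\ell/P$ apart, and cells in $\Sigma_\delta$ have diameter at most $P\ell$;*

*(b) $\Gamma$ meets $\partial\Sigma_\delta$ exactly at the midpoints of the boundary edges;*

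*(c) each vertex of $\Gamma$ is a midpoint vertex or has exactly three nearest sites, and in the second case it is at least $\ell/P$ from their three pairwise midpoints;*

*(d) edges have length at least $\ell/P$, adjacent edges make angles at least $1/P$, and disjoint edges are at least $\ell/P$ apart.*

*Proof.* We use the perturbation method of [BDG]. Let $P_1\ell$ bound the lengths of the boundary edges. Add to the boundary vertices a maximal $\ell$-separated set among the points at distance at least $10P_1\ell$ from the boundary. The count follows from $\int\sigma^{-2}\le P$. Every point is within $R=100P_1\ell$ of a site.

Move the interior sites one at a time, each by at most $\ell/10$. Keep each at distance $\beta\ell$ from every position that would make it concyclic with three earlier sites within $10R$, or form a right triangle with two of them. Boundary sites count as earlier. The forbidden positions lie on at most $P$ circles and lines, each of which excludes area $O(\beta\ell^2)$. So $\beta=1/P$ is possible.

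Now (a) holds. So does (b), because the boundary turns by at most $P\delta$ at each vertex and the interior sites are far from it. Three nearby boundary sites have circumradius much larger than $R$. Hence every triple defining a Voronoi vertex contains an interior site.

Three points at mutual distances at least $\ell/P$ on a circle of radius at most $P\ell$ form a triangle with all angles at least $1/P$. Their circumcircle therefore depends on them with Lipschitz constant $P$. If a Voronoi edge had very small length $\mu\ge0$, the last placed of its four sites would be within $P\mu$ of the circle through the other three. So $\mu\ge\ell/P$. In the same way, a circumcentre within $\mu$ of a side's midpoint puts the last of three sites within $P\mu$ of a forbidden right triangle.

This proves (c) and the first two claims of (d). Finally, each cell is convex in the chart and contains a disc of radius $\ell/P$ about its site. So two nearby points of $\Gamma$ on one cell are joined in $\Gamma$ by a path at most $P$ times their distance. Cutting a short segment at the cell boundaries gives the same for any two nearby points of $\Gamma$. This proves the last claim. ∎

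Put $\iota(p)=F(p)$ at the interior sites, so that (3) holds at all sites. From now on, measure lengths locally in units of $\ell$. Put
$$\Phi(x,t)=F(x)+t\nu(x),\qquad \Lambda(x,t)=F(x_0)+dF_{x_0}(x-x_0)+t\nu(x_0).$$
By Proposition 5(i), the singular values of $dF$ lie in $[\eta/P,\eta P]$, and
$$\Phi=\Lambda+O(Q\delta)\quad\text{for }|x-x_0|,|t|\le Q. \tag{4}$$
The affine map $\Lambda$ and its inverse are $Q$-Lipschitz.

### 5.2 The vertices of $\Gamma$

For each vertex $v$ of $\Gamma$ we find $Y_v\in S$, $X_v\in\mathbb R^3$ and $t_v>0$ such that, for every nearest site $p$ of $v$,
$$|X_v-\iota(p)|=|Y_v-p|, \tag{5}$$
$$X_v=\Phi(v,t_v)+O(Q\delta),\qquad |Y_v-v|+\bigl|t_v-|v-p|\bigr|\le P\eta. \tag{6}$$

Suppose $v$ has three nearest sites $p_1,p_2,p_3$, at distance $R_v$. We solve
$$|Y-p_i|^2-|\Phi(v,t)-\iota(p_i)|^2=0\qquad(i=1,2,3).$$
Since $|F(v)-\iota(p_i)|\le P\eta$, this system differs from $|Y-p_i|^2-t^2=0$ by at most $P\eta$ in $C^1$. The latter has the solution $(v,R_v)$, where its Jacobian determinant has absolute value $16R_v\operatorname{Area}(p_1p_2p_3)\ge1/P$. The inverse function theorem gives $(Y_v,t_v)$, and we put $X_v=\Phi(v,t_v)$.

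Suppose $v$ is the midpoint of $p$ and $q$. Put $Y_v=v$ and
$$t_v=\tfrac12\sqrt{|p-q|^2-|\iota(p)-\iota(q)|^2},\qquad X_v=\tfrac12(\iota(p)+\iota(q))+t_v\nu',$$
where $\nu'$ is a unit vector perpendicular to $\iota(p)-\iota(q)$ and within $Q\delta$ of $\nu(v)$. Such a vector exists by (3) and (4). On the boundary we take $X_v$ to be the tent point $m$, which has this form.

### 5.3 The ridges

Let $vw$ be an edge of $\Gamma$ between sites $p$ and $q$. Choose intrinsic coordinates $(\xi,\tau)$ in which
$$p,q=(\mp E,0),\qquad v=(0,\hat\tau_v),\qquad w=(0,\hat\tau_w),\qquad 0\le\hat\tau_v<\hat\tau_w .$$
Choose the origin of $\mathbb R^3$ so that $\iota(p),\iota(q)=\mp e$. Then $|e|\le P\eta E$. Define a number $h$ and a Euclidean norm on $\mathbb R^3$ by
$$h^2=E^2-|e|^2,\qquad \|X\|^2=|X|^2-(X\cdot e)^2/E^2 .$$

Say that $X$ *matches* $Y=(\xi,\tau)$ if its distances to $\iota(p),\iota(q)$ equal those of $Y$ to $p,q$. Adding and subtracting the squared equations shows that this is equivalent to
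$$\xi=X\cdot e/E,\qquad \|X\|^2=\tau^2+h^2 .$$
For two matching pairs it follows that
$$|X-X'|^2-|Y-Y'|^2=\|X-X'\|^2-(\tau-\tau')^2. \tag{7}$$
So it suffices to fold a straight line, at distance $h$ from the origin, into a narrow planar sector.

By (5), $X_v$ and $X_w$ match $Y_v$ and $Y_w$. Write the $\tau$-coordinates of $Y_v,Y_w$ as $h\tan\theta_v$ and $h\tan\theta_w$. By Lemma 6 and (6),
$$\theta_v\ge0,\qquad \omega:=\theta_w-\theta_v\ge1/P .$$
Let $\gamma$ be the angle between $X_v$ and $X_w$ for the norm $\|\cdot\|$. By (3), (4) and (6),
$$X_v=t_v\nu+\hat\tau_v\,dF(\partial_\tau)+O(Q\delta),$$
and likewise for $w$. The ratios $\hat\tau_v/t_v$ and $\hat\tau_w/t_w$ are within $P\eta$ of the values of $\tau/\sqrt{\tau^2+E^2}$ at $\hat\tau_v$ and $\hat\tau_w$, so they differ by at least $1/P$. Therefore
$$\eta/P\le\gamma\le\eta P .$$

Put $J=\lceil\omega/\gamma\rceil$, so that $3\le J\le P/\eta$. Divide $[\theta_v,\theta_w]$ by points $\theta_0<\dots<\theta_{2J-1}$ into steps of alternating lengths
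$$s_+=\frac{\omega+\gamma}{2J},\qquad s_-=\frac{\omega-\gamma}{2J-2},$$
beginning and ending with $s_+$. Let $\varphi_0=0$, and let $\varphi_i$ alternately increase by $s_+$ and decrease by $s_-$.

Then $\varphi_{2J-1}=\gamma$. Both steps lie in $[\gamma/4,2\gamma/3]$, and $(J-1)(s_+-s_-)=\gamma-s_+\ge\gamma/3$. Hence
$$\frac{\gamma}{3J}\le\varphi_i\le\gamma-\frac{\gamma}{3J}\qquad(0<i<2J-1). \tag{8}$$

In the plane spanned by $X_v$ and $X_w$, use $\|\cdot\|$-polar coordinates, with angle measured from $X_v$ towards $X_w$. Define
$$X_i=\text{the point of radius }\frac h{\cos\theta_i}\text{ and angle }\varphi_i,\qquad Y_i=\Bigl(\frac{X_i\cdot e}E,\ h\tan\theta_i\Bigr).$$
These pairs match, and they run from $(X_v,Y_v)$ to $(X_w,Y_w)$. Since $|\varphi_{i+1}-\varphi_i|=\theta_{i+1}-\theta_i$, the cosine rule gives
$$\|X_{i+1}-X_i\|=h\tan\theta_{i+1}-h\tan\theta_i .$$
By (7), *the triangles $pY_iY_{i+1}$ and $\iota(p)X_iX_{i+1}$ are congruent*, and likewise for $q$. We call the polygon $(X_i)$ a *ridge*.

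The intrinsic triangles triangulate $\Sigma_\delta$. To see this, note that along the polygon $(Y_i)$ we have $|\xi|\le P\eta$ and $|\Delta\xi|\le P\eta\,\Delta\tau$. So each $pY_iY_{i+1}$ has the same orientation as $pvw$. Subdivide the edges of $\Gamma$ proportionally, and cone them to the sites. Map this triangulation to $S$ by sending the subdivision points to the $Y_i$, and extend by the identity outside $\Sigma_\delta$. The resulting map $S\to S$ is homotopic to the identity and preserves orientation on every triangle. It is thus a branched covering of degree one, hence a homeomorphism.

Call the new triangulation $\mathcal T$. Put $\iota(Y_i)=X_i$ and extend affinely. Together with §4, this defines a continuous map $\iota:S\to\mathbb R^3$ that is an isometry on each of at most $Pk^2/\eta$ triangles.

## 6. The map is injective

### 6.1 A model in $\Sigma_\delta\times\mathbb R$

Place each site $p$ at $(p,0)$. In the coordinates of §5.3 write $X_i=\alpha X_v+\beta X_w$, and place the corresponding model vertex at
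$$\hat X_i=\bigl((0,\ \alpha\hat\tau_v+\beta\hat\tau_w),\ \alpha t_v+\beta t_w\bigr).$$
The ends of the model ridge are $(v,t_v)$ and $(w,t_w)$, so the definitions agree at shared vertices.

Let $r,r_v,r_w$ be the $\|\cdot\|$-norms of $X_i,X_v,X_w$. The sine rule gives
$$\alpha r_v=r\,\frac{\sin(\gamma-\varphi_i)}{\sin\gamma},\qquad \beta r_w=r\,\frac{\sin\varphi_i}{\sin\gamma},\qquad r\le\alpha r_v+\beta r_w\le(1+\gamma^2)r .$$
In particular $0\le\alpha,\beta\le P$. Extend the model affinely over $\mathcal T$, writing $z\mapsto\hat z$. Then (3), (4) and (6) give
$$\iota(z)=\Lambda(\hat z)+O(Q\delta)\quad\text{for $z$ within $Q$ of }x_0. \tag{9}$$

**Each interior vertex of a model ridge lies over its edge $vw$, at horizontal distance at least $1/Q$ from both ends.**

To prove this, put $\mu_v=\hat\tau_v/r_v$ and $\mu_w=\hat\tau_w/r_w$. As in §5.3, $\mu_w-\mu_v\ge1/P$. Using $r\ge r_v$ and (8),
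$$\alpha\hat\tau_v+\beta\hat\tau_w=\mu_v(\alpha r_v+\beta r_w)+(\mu_w-\mu_v)\beta r_w\ge\hat\tau_v+1/Q .$$
The last angular step is at least $\gamma/4$ and $\theta_w\ge1/P$, so $r\le(1-\gamma/P)r_w$. As $\gamma\le P\eta$ is small,
$$\alpha\hat\tau_v+\beta\hat\tau_w\le\mu_w(1+\gamma^2)r\le\hat\tau_w-1/Q .$$

### 6.2 Disjoint simplices stay apart

**Lemma 7.** *Disjoint simplices of $\mathcal T$ have $\iota$-images at least $1/Q$ apart, in units of the larger of their scales $\ell$.*

*Proof.* We first prove this in the model, for simplices in a common chart.

Suppose both simplices belong to one ridge. The radius $\|X\|$ is monotone along the ridge and increases by at least $1/Q$ on each edge. So they are $1/Q$ apart in space, and by (9) also in the model.

Suppose they belong to different ridges. If the two edges of $\Gamma$ are disjoint, use Lemma 6(d). If the edges share a vertex $v$, one of the simplices does not contain $(v,t_v)$. By §6.1 its horizontal projection stays $1/Q$ from $v$, and hence $1/Q$ from the other edge.

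In general, let $\hat z,\hat z'$ be points of the two model simplices, at a small distance $d$. If the first simplex contains a site $p$, write $\hat z=(1-s)(p,0)+s\hat x$, with $\hat x$ in its ridge part. By convexity of the cell of $p$, the projection of $\hat z$ is at least $(1-s)/P$ from the complement of the open cell. The second simplex does not contain $p$, so it projects into that complement. Thus $1-s\le Pd$. In particular the ridge part is nonempty, and $|\hat z-\hat x|\le Pd$.

The same holds for $\hat z'$. So the disjoint ridge parts are within $Pd$ of each other, which forces $d\ge1/Q$.

Now suppose the $\iota$-images of two disjoint simplices come within distance $1$. Each image is within $P$ of the $F$-image of a point of the simplex. By Proposition 5(ii), the simplices are within $P/\eta$ of each other in $S$. So one affine map $\Lambda$ serves for both in (9). It preserves the model separation up to a factor $Q$, and the error $O(Q\delta)$ is smaller once $\delta$ is small enough. ∎

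Let $z\ne z'$ be points of $\Sigma_\delta$. Subtract their barycentric coordinate vectors and normalize the positive and negative parts. This gives
$$\iota(z)-\iota(z')=\mu\bigl(\iota(z_1)-\iota(z_1')\bigr),\qquad\mu>0, \tag{10}$$
where $z_1,z_1'$ lie in disjoint faces of the smallest simplices containing $z,z'$, respectively. By Lemma 7, $\iota$ is injective on $\Sigma_\delta$.

### 6.3 The tents

Suppose $z\in\Sigma_\delta$ and $\iota(z)$ lies in a tent triangle of $B$. By Proposition 5(iv), $z$ is in the collar of one rim. By (iii), $\iota(z)$ is then at most $P$ in front of the plane of that rim, in the units $\ell$ of that rim.

The tent triangle is the join of a simplex at this end and a simplex at the other end. So
$$\iota(z)=\iota(z')+s\,u',\qquad s\ge0,$$
where $z'$ lies on the boundary polygon at this end, and $u'$ is a unit vector within $P\delta$ of the meridian direction $u$ pointing into $B$. The bound on the axial position gives $s\le P$.

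If $s=0$, then $z=z'$ is a common boundary point. Suppose $s>0$. In (10) the point $z_1'$ also lies on the boundary polygon. Lemma 7 gives
$$u\cdot\bigl(\iota(z_1)-\iota(z_1')\bigr)\ge1/Q. \tag{11}$$

Base $\Lambda$ at the point $x_0$ of the smooth boundary curve nearest to $z'$, and take $u$ there. By Proposition 5(ii), $z_1$ and $z_1'$ are within $Q$ of $x_0$. By (iii), $u\cdot(\Lambda(x,t)-F(x_0))$ equals $\eta$ times the component of $x-x_0$ along the normal pointing into $B$. Within distance $Q$ of $x_0$, this is at most $Q\delta$ over $\Sigma_\delta$, and at least $-Q\delta$ over its boundary polygon. By (9), the left side of (11) is at most $Q\delta$. For small enough $\delta$ this is a contradiction.

Thus $\iota$ is injective on $S$. It has at most $Pk^2/\eta=N^{O(1)}$ faces, which proves Theorem 1. ∎

## 7. Universal triangulations

Theorem 2 follows from Theorem 1 and the next proposition, since subdividing the faces of an origami embedding linearly gives another one.

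**Proposition 8.** *For all $g,M$ there is a triangulation $U$, with $(g+M)^{O(1)}$ faces, that is isomorphic to a linear subdivision of every simplicial triangulation $T$ of the orientable genus $g$ surface with at most $M$ faces.*

*Proof.* We use three published results.

1. For $g\ge1$, the surface has a system of loops that cuts it into the standard $4g$-gon and crosses the edges of $T$ transversally $O(gM)$ times [LPVV].
2. A plane triangulation with $V$ vertices has a straight-line drawing on an integer grid of side $O(V)$ [FPP].
3. Suppose no interior edge of a triangulated disc joins two boundary vertices. Then every homeomorphism from its boundary to the boundary of a convex polygon, linear on edges, extends to a homeomorphism onto the polygon that is linear on faces [Fl].

We first build a triangulation $U_0$ such that, for every $T$, some homeomorphism of surfaces carries the 1-skeleton of $T$ into that of $U_0$. Take $K=C(g+1)M$. Let $\mathcal A$ be the arrangement, in the sphere $\mathbb R^2\cup\{\infty\}$, of all segments between integer points of $[-K,K]^2$. If $g=0$, result 2 shows that any triangulation containing $\mathcal A$ will do.

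If $g\ge1$, cut as in result 1 and collapse the boundary of the polygon to a point $o$. Subdivide the resulting plane graph, extend it to a triangulation, and draw it in $\mathcal A$ with $o$ at the origin. Remove a small fixed disc about the origin. What remains is a fixed disc containing a drawing of the cut graph. The loose ends of that graph lie among a fixed set of $O(K^2)$ boundary points.

Attach an annulus $\mathbb R/\mathbb Z\times[0,1]$ to this disc. Divide its outer circle into $4g$ sides, each carrying $K$ terminals, compatibly with the side pairing. Draw all straight segments from the inner points to the terminals with horizontal displacement at most $2$. Any injection that preserves cyclic order has a monotone lift of displacement at most $2$, so it is realized by disjoint segments. Hence the loose ends can be routed to correctly paired terminals.

Glue the sides and triangulate the whole arrangement. This gives $U_0$, of polynomial size.

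Let $U$ be the barycentric subdivision of $U_0$. Each face of $T$ corresponds to a disc in $U$ in which no interior edge joins two boundary vertices. Space the vertices evenly along each edge of $T$, and apply result 3 in every face. ∎

## 8. Proof of Theorem 3

The idea is that an embedding with few faces gives too short a description of $(a,b)$.

By Friedman's theorem [Fr], with probability tending to $1$ the 4-regular graph defined by $a,b$ has second eigenvalue less than $7/2$. In particular it is connected. Consider such a pair, and suppose that $S=S(a,b)$ has an origami embedding $\iota$ with at most $Km$ faces, where $1\le K\le\sqrt{\log m}$.

**Good squares.** Let $x_i$ be the image of the centre of square $i$, and let $\bar x$ be the mean of these points. The map $\iota$ is 1-Lipschitz, so the spectral gap gives $\sum|x_i-\bar x|^2\le4m$. Hence all but $m/100$ squares are mapped into the ball $D$ of radius $21$ about $\bar x$.

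The part of any face that is mapped into $D$ is convex, of diameter at most $42$. Developing it onto the unit grid in the plane shows that it meets the interiors of at most $2000$ squares.

Call a square *good* if it is mapped into $D$ and its interior meets at most $K'=200000K$ faces. All but $m/50$ squares are good.

**A graph with a short description.** Take a cubical grid of mesh $\varepsilon=1/(100K')$ in $\mathbb R^3$. Averaged over translations, its lines meet $\iota(S)$ in at most $3m/\varepsilon^2$ points. So we can place it in general position with at most $V=\lceil4m/\varepsilon^2\rceil=O(K^2m)$ such points. Fix a box of $O(K^3)$ grid cubes containing $D$ in its interior.

Define a graph $H$ as follows. Its vertices are the points of $\iota(S)$ on the grid edges of the box. Its edges are the arcs between them in which $\iota(S)$ meets the two-dimensional grid faces. It has degree at most $4$.

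Because $\iota$ is injective, the arcs in each grid face form a noncrossing matching. A set of $j$ points on a circle has at most $2^j$ such matchings. The graph $H$ is determined by these matchings and by the number of vertices on each grid edge. So the number of possible graphs is at most
$$(V+1)^{O(K^3)}\,2^{4V}=e^{O(K^2m)}. \tag{12}$$

**Recovering the gluing.** A *domino* is the union of two adjacent open good squares and the open side between them. It meets at most $2K'$ faces. Each face meets a grid cube in a convex set of diameter at most $\sqrt3\varepsilon$. Therefore:

$(*)$ A path in a domino or an open good square, whose image lies in one closed grid cube, has endpoints at distance at most $2\sqrt3K'\varepsilon<1/20$ in $S$.

In a horizontal domino, with coordinates in $(0,2)\times(0,1)$, consider the rectangle $[0.1,1.9]\times[0.4,0.6]$. Its top and bottom are at least $0.2$ apart in $S$, as one sees by projecting to $\mathbb R^2/\mathbb Z^2$. By $(*)$, no path in it from top to bottom avoids the preimage of the grid planes. By planar duality, that preimage contains a left-to-right crossing of the rectangle.

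The same argument gives lengthwise crossings of vertical dominoes. It also gives, in each good square $i$, a horizontal crossing of $[0.1,0.9]\times[0.4,0.6]$ and a vertical crossing of $[0.4,0.6]\times[0.1,0.9]$. These two meet, and by $(*)$ they contain a vertex $z_i$ of $H$.

The crossing of a domino meets the crossings in both its squares. So if $i$ and $a(i)$ are good, then $z_i$ and $z_{a(i)}$ are joined by a simple path of $H$ inside their domino, and likewise for $b$. Each point lies in at most four dominoes, so these paths have at most $4V$ edges in total.

The pair $(a,b)$ is therefore determined by the following data:

- the graph $H$, counted in (12);
- the set of vertices $z_i$ and their labels, with at most $2^Vm!$ possibilities;
- the paths, each followed by an end symbol or replaced by a symbol meaning "absent", with $e^{O(V)}$ possibilities;
- the at most $4m/50$ values of $a$ and $b$ that involve a square that is not good, with at most $m^{m/10}$ possibilities.

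There are $(m!)^2$ pairs in all. The proportion under consideration is thus at most
$$m^{m/10}e^{O(K^2m)}/m!\,.$$
This tends to $0$ when $K=c\sqrt{\log m}$ and $c$ is small enough. ∎
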